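\documentclass[12pt]{article}
\usepackage{mathtools,amsfonts,amssymb,amsthm}
\usepackage[height=9.3in,width=6.5in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{cited}{Theorem}
\renewcommand{\thecited}{\Alph{cited}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The limit shape of the abelian sandpile\\ on random planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We grow an abelian sandpile from a single source on a random planar map weighted by its number of spanning trees. We prove that the pile has a limit shape, a harmonic ball of $\sqrt2$-Liouville quantum gravity, and that the sand covers this ball with constant density. We prove the same for mated-CRT maps with $\gamma\in[\sqrt2,2)$. The proofs combine the minimum principle for recurrent sandpiles with the roughness of the Liouville measure.
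\end{abstract}

\section{Introduction}

Sun and Wilson \cite{SW} studied the abelian sandpile on random planar maps. In their model a map is weighted by its number of recurrent sandpiles, which is also its number of spanning trees. They proved that the stationary density tends to $5/2$ grains per vertex, or $5/4$ grains per edge. Maps with this weight are now known to converge to Liouville quantum gravity (LQG), both under conformal embeddings \cite{Holden,HY} and as metric spaces \cite{OA1}. This raises the question of what the sandpile becomes in the limit.

We answer the question for the sandpile grown from a point source. The pile fills an LQG harmonic ball at constant density, and the identity element of the sandpile group has this same constant density. In particular, the macroscopic patterns that sandpiles form on $\Z^2$ do not occur.

\subsection{Planar maps, spanning trees, and Liouville quantum gravity}

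Our graphs may have loops and multiple edges. We write $\deg(x)$ for the number of half-edges at $x$, and $\Delta u(x)=\sum(u(y)-u(x))$, where the sum runs over these half-edges and $y$ is the other end. The random walk $X$ crosses a uniformly chosen half-edge at rate one. Its expectation from $x$ is $\EE_x$, and its exit time from a set $B$ is $\tau_B$.

Let $M_n$ be a rooted planar map with $n$ edges, chosen with probability proportional to its number of spanning trees, and let
\begin{equation}\label{eq:mun}
\mu_n=\frac1{2n}\sum_x\deg(x)\,\delta_x .
\end{equation}
The \textit{sink\/} $q$ is the root vertex, and the \textit{source\/} $o$ is the vertex at an independent uniformly random corner.

We refer to \cite{DS,DMS,BP} for the $\gamma$-LQG area measure $\mu$ and for quantum spheres and cones. The measure $\mu$ has full support, and $\mu(B_r(z))\le Cr^\beta$ locally uniformly for some $\beta>0$. Hence bounded compactly supported densities with respect to $\mu$ have continuous logarithmic potentials. \textit{Liouville Brownian motion\/} is standard planar Brownian motion time-changed by $\mu$. Its expected occupation measure in a disk $D$, from $z$, is $2G_D(z,y)\,\mu(dy)$, where $G_D$ is the Dirichlet Green's function of $-\Delta$. We take the following result as given.

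\begin{cited}[\cite{OA1,OA2}]\label{thm:A}
With its graph distance deterministically rescaled, $(M_n,\mu_n)$ converges in law, in the Gromov--Hausdorff--Prokhorov topology, to the unit-area $\sqrt2$-quantum sphere with its LQG metric and area measure $\mu$. Jointly with this, the conditional law of $(X_{ns})_{s\ge0}$ started from $\mu_n$ converges to the law of Liouville Brownian motion started from $\mu$.
\end{cited}

The LQG metric induces the usual topology of the sphere. We work in a coupling where this convergence holds almost surely, jointly with that of $o$ and $q$, and we choose conformal coordinates in which $o\to0$ and $q\to\infty$. Each vertex is identified with a nearest point of the limit space. A subset of $\C$ then also denotes the set of vertices lying in it. For this model we put $m_n=n$.

Our second model is the \textit{mated-CRT map\/} \cite{GMS}. Let $\eta$ be a space-filling SLE$_{16/\gamma^2}$ on an independent $\gamma$-quantum cone, parametrized by $\mu$ with $\eta(0)=0$. By \cite{DMS} it is encoded by a two-sided planar Brownian motion $(L,R)$. The vertex $i\in\Z$ sits at $\eta(3i/n)$ and has the time interval $K_i=[3(i-1)/n,3i/n]$. Consecutive vertices are joined by an edge. Other vertices $i<j$ are joined once for each $Y\in\{L,R\}$ such that both $\min_{K_i}Y$ and $\min_{K_j}Y$ are at most the minimum of $Y$ between $K_i$ and $K_j$. The result is a planar triangulation of mean degree $6$, in which adjacent cells $\eta(K_i)$ intersect. We define $\mu_n$ by \eqref{eq:mun} and take $o=0$. There is no sink.

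\begin{cited}[{\cite[Theorem 1.2]{BeG}}]\label{thm:B}
For the mated-CRT map there are deterministic numbers $m_n\asymp n$ such that the conditional law of $(X_{m_ns})_{s\ge0}$ converges in probability to the law of Liouville Brownian motion, uniformly over starting points in compact sets.
\end{cited}

For $0<t<\mu(\C)$, let $U_t$ be the continuous function on $\C\setminus\{0\}$, bounded near $\infty$, such that
\begin{equation}\label{eq:obstacle}
U_t\ge0,\qquad \Delta U_t=\mu|_{\Lambda_t}-t\,\delta_0,\qquad \Lambda_t=\{U_t>0\}\cup\{0\}.
\end{equation}
The set $\Lambda_t$ is the \textit{harmonic ball\/} of mass $t$. Bou-Rabee and Gwynne \cite{BG1} constructed LQG harmonic balls from this obstacle problem. Existence and uniqueness in the form stated here will come out of Section~\ref{sec:shape}.

\subsection{The abelian sandpile model}

A sandpile \cite{BTW} assigns a number $\sigma(x)\ge0$ of grains to each vertex. It is \textit{stable\/} at $x$ if $\sigma(x)<\deg(x)$. An unstable vertex other than the sink \textit{topples\/} by sending a grain along each of its half-edges.

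We put $N_n$ grains at $o$, none elsewhere, and topple until no more topplings are possible. The outcome does not depend on the order \cite{Dhar,HLMPPW}. The \textit{odometer\/} $u_n(x)$ is the number of times that $x$ topples. The final configuration and the toppled set are
\[
\sigma_n=N_n\delta_o+\Delta u_n,\qquad A_n=\{u_n>0\}.
\]
Here $\sigma_n(q)$ counts the grains absorbed by the sink. We also regard $\sigma_n$ as a measure.

Let $B$ be a finite set of vertices, other than the whole graph, and treat its complement as a sink. Each class of configurations on $B$ modulo topplings contains exactly one recurrent sandpile. The one in the class of $0$ is the \textit{identity\/} $\iota_B$ of the sandpile group.

\subsection{Sandpile growth on random planar maps}

\begin{theorem}\label{thm:tree}
There is a deterministic sequence $\rho_n$, with all its limit points in $[1,\frac32]$, such that the following holds on $M_n$. Let $0<t<1$ and $N_n=(t+o(1))\rho_nn$. Then, in probability,
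\begin{equation}\label{eq:shape}
\mu_n|_{A_n}\to\mu|_{\Lambda_t}\qquad\text{and}\qquad \frac{\sigma_n}{\rho_nn}\to\mu|_{\Lambda_t}
\end{equation}
weakly on the sphere, and
\begin{equation}\label{eq:odometer}
\frac{u_n}{\rho_nm_n}\to U_t\qquad\text{uniformly on compact subsets of }\C\setminus\{0\}.
\end{equation}
\end{theorem}

So every compact subset of $\Lambda_t\setminus\{0\}$ topples completely, and the toppled set has negligible volume outside $\Lambda_t$. Throughout $\Lambda_t$ the pile holds $\rho_n+o(1)$ grains per edge on average.

\begin{theorem}\label{thm:crt}
Let $\gamma\in[\sqrt2,2)$. There is a deterministic sequence $\rho_n$, with all its limit points in $[1,2]$, such that \eqref{eq:shape} and \eqref{eq:odometer} hold on the $\gamma$-mated-CRT map for every $t>0$ and $N_n=(t+o(1))\rho_nn$.
\end{theorem}

\begin{theorem}\label{thm:identity}
In either model, for each disk $D\subset\C$, the signed measure $\iota_D/n-\rho_n\mu_n$ tends to $0$ vaguely on $D$, in probability. Moreover $\rho_{n'}-\rho_n\to0$ whenever $n,n'\to\infty$ and $n'/n$ converges in $(0,\infty)$.
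\end{theorem}

The situation on $\Z^2$ is quite different. Levine and Peres \cite{LP} bounded the pile between two disks of different radii. Pegden and Smart \cite{PS} proved that it has a weak scaling limit, and Bou-Rabee \cite{B} extended this to random initial configurations. That limit depends on the lattice. It solves a fully nonlinear equation governed by an Apollonian circle packing \cite{LPS}, and its density displays fractal patterns. Bou-Rabee, Cooperman, and Dario \cite{BCD} conjectured that the patterns disappear on a supercritical percolation cluster.

On random maps, the closest earlier work is by Bou-Rabee and Gwynne \cite{BG2}. They proved that internal DLA and the divisible sandpile on mated-CRT maps converge to harmonic balls. In those models every full site holds one unit of mass, so the density is known in advance. In the abelian sandpile the mass at a site is dictated by the integrality of the odometer, and the difficulty is to show that it averages to a constant.

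The mechanism is the following. When two recurrent sandpiles differ by the Laplacian of an integer function, that function has no local extrema. On $\Z^2$ their densities can still differ, because the function can be a saddle. But $\mu$ has dimension $2-\gamma^2/2$, which is at most $1$ when $\gamma\ge\sqrt2$. Any difference in density then creates wells that no slope can remove. Tree-weighted maps lie exactly at the threshold for this argument.

We do not prove that $\rho_n$ converges, and we do not claim that it is close to the stationary value $5/4$. The limit shape does not depend on these questions. We also do not rule out thin tentacles of $A_n$ that have volume and odometer $o(n)$. Theorem~\ref{thm:tree} relies on the recent preprints behind Theorem~\ref{thm:A}, while Theorem~\ref{thm:crt} relies only on published results. (The invariance principle of \cite{Holden} is for a walk that ignores edge multiplicities, so it does not apply to our sandpile.)

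\bigskip
Section~\ref{sec:min} gives the minimum principle, and Section~\ref{sec:lqg} shows that Liouville potentials violate it. In Section~\ref{sec:limits} we pass from the maps to the continuum. Theorem~\ref{thm:A} only concerns typical starting points, so in Section~\ref{sec:forests} we use two-component forests and unicycles to control the walk from every vertex. We prove Theorem~\ref{thm:identity} in Section~\ref{sec:identity}, and Theorems~\ref{thm:tree} and~\ref{thm:crt} in Section~\ref{sec:shape}.

\section{Recurrent sandpiles and the minimum principle}\label{sec:min}

For $x\in F$, let $\deg_F(x)$ be the number of half-edges at $x$ whose other end is in $F$. By Dhar's criterion \cite{Dhar,HLMPPW}, a stable sandpile $\sigma$ is recurrent on a finite set $B$ exactly when every nonempty $F\subset B$ contains a vertex with $\sigma(x)\ge\deg_F(x)$. In particular, recurrence passes to subsets. The next two lemmas are standard. The second is a form of the least action principle \cite{FLP}, and comparisons of this kind also underlie \cite{PS,B}.

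\begin{lemma}\label{lem:recurrent}
The sandpile $\sigma_n$ is recurrent on $A_n$. If $\sigma$ is recurrent on $B$, then at most $\sum_{x\in B}\sigma(x)$ edges have both ends in $B$.
\end{lemma}

\begin{proof}
Given $F\subset A_n$, let $x\in F$ be the vertex whose last toppling comes first. From that toppling on, $x$ receives a grain along each of its half-edges into $F$, and it never topples again. For the second claim, start with $F=B$ and repeatedly delete a vertex with $\sigma(x)\ge\deg_F(x)$.
\end{proof}

\begin{lemma}\label{lem:min}
Suppose that $\sigma$ is recurrent on $B$, that $\sigma'$ is stable on $B$, and that $\sigma'-\sigma=\Delta w$ on $B$ with $w$ integer-valued. Then $\min_Bw\ge\min_{\partial B}w$, where $\partial B$ is the set of outside neighbors of $B$.
\end{lemma}

\begin{proof}
Suppose not, and let $F$ be the set of minimizers of $w$ in $B$. For $x\in F$, integrality gives $\Delta w(x)\ge\deg(x)-\deg_F(x)$. Hence $\sigma(x)=\sigma'(x)-\Delta w(x)<\deg_F(x)$ for every $x\in F$, contradicting recurrence.
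\end{proof}

By definition, $\iota_B=\Delta v_B$ on $B$ for an integer function $v_B$ that vanishes off $B$. Since $0\le\iota_B\le\deg$,
\begin{equation}\label{eq:vB}
|v_B(x)|\le\EE_x\tau_B .
\end{equation}

\section{Local minima of Liouville potentials}\label{sec:lqg}

\begin{proposition}\label{prop:wells}
Let $\gamma\in[\sqrt2,2)$, and let $\mu$ be the area measure of a $\gamma$-quantum sphere or cone. Almost surely, the following holds for every open set $D$ and every continuous $W$ on $D$ such that $\Delta W=g\mu$ with $g$ bounded. For $\mu$-almost every $z\in D$ with $g(z)>0$,
\begin{enumerate}
\item[\textup{(a)}] $z$ is not a local minimum of $W$, and
\item[\textup{(b)}] $z$ has arbitrarily small neighborhoods on whose boundaries $W>W(z)$.
\end{enumerate}
\end{proposition}

The statement is local and conformally invariant. It is also unchanged when $\mu$ is multiplied by a positive continuous function. Away from the marked points, the fields of the sphere and cone are locally absolutely continuous with respect to a Gaussian free field (GFF) plus a continuous function \cite{DMS}. So we may let $\mu$ be the measure of a whole-plane GFF.

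We first show that, near a typical point, there are scales at which one small disk outweighs everything else. Put $S=B_{1/4}(1)$, $\omega(y)=\log(1+1/|y|)$, and
\[
\mathcal D_z(r)=r+\int_{B_1(z)\setminus(z+rS)}\omega\Big(\frac{y-z}r\Big)\,\mu(dy).
\]

\begin{lemma}\label{lem:dominant}
Almost surely, for $\mu$-almost every $z$,
\[
\limsup_{r\to0}\ \mu(z+rS)/\mathcal D_z(r)=\infty .
\]
\end{lemma}

\begin{proof}
Mass at positive distance from $z$ contributes $O(r)$ to $\mathcal D_z(r)$, so the property is local. By the description of the field at a $\mu$-typical point \cite[Section 3.3]{DS}, it suffices to take $z=0$ and the field $h=h^{\C}-\gamma\log|\cdot|$, where $h^\C$ is a whole-plane GFF with zero average on the unit circle.

Split $h^\C$ into its circle averages about $0$, which form a Brownian motion $B_s$ in $s=\log(1/|y|)$, and its independent lateral part. In the unit disk this gives
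\[
\mu(dy)=|y|\,e^{Y_s}\,\nu(dy),\qquad Y_s=\gamma B_s+(\gamma^2/2-1)s .
\]
Here $\nu$ depends only on the lateral part, its law is invariant under dilations, and its mean is a multiple of $dy/|y|^2$. Since $\gamma\ge\sqrt2$, the drift of $Y$ is nonnegative, so the time $\zeta_k$ at which $Y$ first hits $k$ is finite. Put $r_k=e^{-\zeta_k-1}$ and
\[
F_k=\frac1{r_ke^k}\Big(r_k+\int_{B_1(0)}\omega(y/r_k)\,\mu(dy)\Big).
\]

We claim that $(F_k)$ is tight. With $a_s=e^{-s}/r_k$,
\[
\E[F_k\mid Y]=e^{-k}+C\int_0^\infty a_s\log(1+1/a_s)\,e^{Y_s-k}\,ds .
\]
The integral over $s\le\zeta_k$ is at most $\int_0^{\zeta_k}e^{Y_s-k}ds$. This has bounded mean, because the expected occupation density of $Y$ at level $k-b$ before time $\zeta_k$ is at most $2b/\gamma^2$. The integral over $s>\zeta_k$ has a law that does not depend on $k$, and it is finite because $Y_s-s$ has negative drift. This proves the claim.

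Let $S'=B_{1/8}(1)$. The positive variable $\mu(r_kS')/(r_ke^k)$ also has a law that does not depend on $k$. So for some constant $K$ and all $k\geq 1$, with probability at least $1/2$,
\[
F_k\le K\qquad\text{and}\qquad\mu(r_kS')\ge r_ke^k/K .
\]
Choose a smooth odd function $\varphi$, supported in $S\cup(-S)$, with $\varphi\ge0$ on $S$ and $\varphi=1$ on $S'$. Its circle averages about $0$ vanish. Given $Y$, adding $J\varphi(\cdot/r_k)$ to $h$ is therefore a Cameron--Martin shift of the lateral part, whose norm does not depend on $k$. This shift multiplies $\mu(r_kS')$ by $e^{\gamma J}$ and does not increase $\mathcal D_0(r_k)$. Hence for each $J>0$ the event
\[
\mu(r_kS)\ge e^{\gamma J}K^{-2}\,\mathcal D_0(r_k),\qquad\mu(r_kS)\ge r_ke^k/K
\]
has probability bounded below, uniformly in $k$. With positive probability it occurs for infinitely many $k$.

So with positive probability there is a sequence $r\to0$ along which $\mu(rS)/r\to\infty$ and $\liminf\mu(rS)/\mathcal D_0(r)\ge e^{\gamma J}K^{-2}$. This event belongs to the germ $\sigma$-field of the GFF at $0$, which is trivial. It therefore has probability one, and we let $J\to\infty$.
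\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wells}]
Let $z$ satisfy Lemma~\ref{lem:dominant} and be a Lebesgue point of $g$ with respect to $\mu$, with $g(z)>0$. By the Besicovitch differentiation theorem, it suffices to treat such points. Let $r\to0$ along a sequence for which $\mathcal D_z(r)=o(\mu(z+rS))$.

Let $\lambda$ be a probability measure on $\{|x|\le5\}$ such that $\int\log^+(1/|x-y|)\,\lambda(dx)\le10$ for all $y$. Put
\[
k_\lambda(y)=\int\log\frac{|x-y|}{|y|}\,\lambda(dx).
\]
Considering $|y|<10$ and $|y|\ge10$ separately gives $|k_\lambda|\le C\omega$, with $C$ absolute. Near $z$, the function $2\pi W$ is the logarithmic potential of $g\mu$ restricted to a small disk, plus a harmonic function. The harmonic function and the mass outside $z+rS$ contribute $O(\mathcal D_z(r))$ to the left side of \eqref{eq:blowup} below. Since $\mu(B_{2r}(z))=(1+o(1))\mu(z+rS)$, we may also replace $g$ by $g(z)$ on $z+rS$. Thus, uniformly in $\lambda$,
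\begin{equation}\label{eq:blowup}
2\pi\!\int\!\big(W(z+rx)-W(z)\big)\lambda(dx)=g(z)\!\int_{z+rS}\!k_\lambda\Big(\frac{y-z}r\Big)\mu(dy)+o\big(\mu(z+rS)\big).
\end{equation}

For (a), let $\lambda$ be uniform on $\partial S$. Then $k_\lambda(y)=\log(1/(4|y|))\le-\log3$ on $S$, so the left side of \eqref{eq:blowup} is negative for small $r$.

For (b), suppose that for every $s\in[4,5]$ there is a point $x_s$ with $|x_s|=s$ and $W(z+rx_s)\le W(z)$. Choose these points measurably, and let $\lambda$ be the law of $x_s$ for uniform $s$. It satisfies our condition because $|x_s-y|\ge|s-|y||$. On $S$ we have $k_\lambda\ge\log(11/5)$. For small $r$ the right side of \eqref{eq:blowup} is then positive, while the left side is not. Hence $W>W(z)$ on some circle about $z$ with radius in $[4r,5r]$.
\end{proof}

\section{Discrete potentials and their limits}\label{sec:limits}

In this section we fix a realization of either model. We call a sequence of values of $n$ \textit{admissible\/} if the following hold along it.
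\begin{enumerate}
\item[(A1)] We have $\mu_n\to\mu$ vaguely on $\C$, $o\to0$, and $q\to\infty$ if there is a sink. The largest spherical length of an edge tends to $0$. For each $z$ and $r$ there is $s>0$ such that, for large $n$, any two vertices in $B_s(z)$ are joined by a path in $B_r(z)$.
\item[(A2)] For each nonnegative $\chi\in C_c(\C)$, the law of $(X_{m_ns})_{s\ge0}$ started from $\chi\mu_n$ converges to that of Liouville Brownian motion started from $\chi\mu$.
\item[(A3)] For each disk $D$, the quantity $\limsup_nm_n^{-1}\max_x\EE_x\tau_D$ is finite, and it tends to $0$ as $D$ shrinks to a point.
\end{enumerate}

For $M_n$, Theorem~\ref{thm:A} gives (A1) and (A2) almost surely. The paths in (A1) are geodesics. We prove (A3) in Section~\ref{sec:forests}.

For mated-CRT maps, every subsequence has a further subsequence that is almost surely admissible. The convergence $\mu_n\to\mu$ follows from the ergodic theorem for the degrees. Edges are short because $\eta$ is uniformly continuous in the spherical metric. Two times with the same image under $\eta$ are linked by a chain of identifications in the trees coded by $L$ and $R$ \cite{DMS}. So the cells that meet a given disk span a connected subgraph, which completes (A1). Theorem~\ref{thm:B} gives (A2).

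For (A3), let $D'$ be $D$ with its radius doubled, and put $\theta=8\sup_z\int G_{D'}(z,y)\mu(dy)$. Liouville Brownian motion leaves $D'$ by time $\theta$ with probability at least $3/4$. By Theorem~\ref{thm:B}, for large $n$ the walk leaves $D$ by time $\theta m_n$ with probability at least $1/2$ from every vertex. Hence $\EE_x\tau_D\le2\theta m_n$.

The next two lemmas adapt arguments used for mated-CRT maps in \cite{GMS,BeG,BG2}. Here the vertex positions need not form a planar drawing, and (A2) only concerns typical starting points.

\begin{lemma}\label{lem:hit}
Assume \textup{(A1)} and \textup{(A2)}. For each $z\in\C$ and $r,\eps>0$ there is $s>0$ such that the following holds for large $n$. If $P$ is a path from $B_s(z)$ to the complement of $B_r(z)$, then the walk from any vertex of $B_s(z)$ hits $P$ before leaving $B_r(z)$ with probability at least $1-\eps$.
\end{lemma}

\begin{proof}
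We first show that paths which appear to cross do meet. Let $P_0$ be a path in $\{|\operatorname{Im}|\le2.5\}$ from $\{\operatorname{Re}\le1\}$ to $\{\operatorname{Re}\ge2\}$. Let $Q_0$ be a path in $\{1.2<\operatorname{Re}<1.8\}$ from $\{\operatorname{Im}<-3\}$ to $\{\operatorname{Im}>3\}$. Take both to be minimal.

Draw $K_5$ as follows. Four vertices form the quadrilateral with corners $\pm10$ and $1.5\pm10i$, and the fifth lies outside it. The two diagonals are $P_0$ and $Q_0$, extended to the corners by straight segments. By (A1), for large $n$ we can follow all the added curves, as closely as we like, by paths in the graph. If $P_0$ and $Q_0$ were disjoint, we would obtain a map of $K_5$ into a planar graph under which disjoint edges have disjoint images. This is impossible by van Kampen's theorem \cite{vK}. The same holds after any fixed translation, dilation, or rotation.

A path from $[-1,1]^2$ to the complement of $[-2,2]^2$ contains a path of type $P_0$, up to rotation by a multiple of $\pi/2$. With probability bounded below, Brownian motion started in $[-1,1]^2$ makes all four rotated crossings of type $Q_0$ before leaving $[-4,4]^2$. We apply this at many scales about $z$. Choose $s\ll s'\ll r$ so that, from any point of $B_s(z)$, with probability greater than $1-\eps/2$, Brownian motion makes the four crossings at some scale between $s$ and $s'$ and again at some scale between $s'$ and $r$.

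This is an open event. By (A2), for large $n$ there is a vertex $y\in B_s(z)$ from which the walk does the same with probability at least $1-\eps/2$.

Let $\psi(x)$ be the probability that the walk from $x$ hits $P\setminus B_{s'}(z)$ before leaving $B_r(z)$. Then $\psi(y)\ge1-\eps/2$, and $\psi$ is harmonic in $B_{s'}(z)$. For $x\in B_s(z)$, the minimum principle gives a path from $x$ out of $B_{s'}(z)$ on which $\psi\le\psi(x)$. The walk from $y$ hits this path before leaving $B_{s'}(z)$ with probability at least $1-\eps/2$. So $\psi(y)\le\psi(x)+\eps/2$.
\end{proof}

Suppose that $H\ge0$ is harmonic in $B_r(z)$, and that $x,x'\in B_s(z)$. There is a path from $x$ out of $B_r(z)$ on which $H\ge H(x)$, so the lemma gives
\begin{equation}\label{eq:harnack}
H(x')\ge(1-\eps)H(x).
\end{equation}
Chaining such inequalities gives the Harnack inequality on compact subsets of any domain, uniformly in large $n$. Applying \eqref{eq:harnack} to $H-\min H$ shows that bounded harmonic functions are asymptotically equicontinuous.

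For a disk $D$, let $G_n^D$ be the discrete Green's function. It vanishes off $D$, is symmetric, and satisfies $\Delta G_n^D(\cdot,y)=-\delta_y$ in $D$.

\begin{lemma}\label{lem:limit}
Consider an admissible sequence and an open set $D$. Suppose that $|\Delta w_n|\le C\deg$ in $D$, and that $w_n=O(m_n)$ locally uniformly in $D$. Then along a subsequence
\[
w_n/m_n\to W\text{ locally uniformly},\qquad\Delta w_n/n\to g\mu\text{ vaguely},
\]
where $W$ is continuous, $g$ is bounded, and $\Delta W=g\mu$. Also, for each disk $D\ni0$, we have $(n/m_n)\,G_n^D(\cdot,o)\to G_D(\cdot,0)$ locally uniformly in $D\setminus\{0\}$.
\end{lemma}

\begin{proof}
In a small disk $B$, the function $w_n$ differs from its harmonic extension by at most $C\max_x\EE_x\tau_B$. By (A3) and \eqref{eq:harnack}, the functions $w_n/m_n$ are asymptotically equicontinuous. So subsequential limits $W$ and $g$ exist.

Suppose first that $w_n$ is harmonic. Integrate $w_n(x)=\EE_xw_n(X_{\tau_B})$ against $\chi\mu_n$ and apply (A2). We find that $W$ agrees with its Poisson integral $\mu$-almost everywhere in $B$, and hence everywhere in $B$.

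In general, take a disk $B$ with $\overline B\subset D$ and $\mu(\partial B)=0$. For $\psi\in C_c(B)$ put
\[
\mathcal P_n\psi(x)=\frac1{m_n}\sum_yG_n^B(x,y)\psi(y)\deg(y)=\frac1{m_n}\EE_x\int_0^{\tau_B}\psi(X_s)\,ds .
\]
These functions are bounded and asymptotically equicontinuous in $B$. By (A3) and the Markov property, $\tau_B/m_n$ has a uniform exponential tail. So (A2) identifies their locally uniform limit as $2\int G_B(\cdot,y)\psi(y)\mu(dy)$.

Let $V_n=m_n^{-1}\sum_yG_n^B(\cdot,y)\Delta w_n(y)$. By symmetry,
\[
\int\psi V_n\,d\mu_n=\frac1{2n}\sum_y\mathcal P_n\psi(y)\,\Delta w_n(y)\longrightarrow\iint\psi(x)G_B(x,y)g(y)\,\mu(dx)\mu(dy).
\]
Since $V_n$ is asymptotically equicontinuous, it converges to $\int G_B(\cdot,y)g(y)\mu(dy)$. Since $w_n/m_n+V_n$ is harmonic in $B$, we get $\Delta W=g\mu$.

Finally, the convergence of $\mathcal P_n\psi(o)$ for $B=D$ says that $(n/m_n)G_n^D(\cdot,o)\,\mu_n\to G_D(\cdot,0)\,\mu$ vaguely. The Harnack inequality then bounds these functions locally away from $0$, and equicontinuity gives their convergence.
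\end{proof}

\begin{corollary}\label{cor:rigid}
Consider an admissible sequence and an open set $D$. Let $w_n$ be integer-valued, with $w_n=O(m_n)$ locally uniformly in $D$ and $\Delta w_n=\xi_n'-\xi_n$ in $D$. Suppose that on each compact subset of $D$, for large $n$, the sandpile $\xi_n$ is recurrent and the sandpile $\xi'_n$ is stable. Then every vague limit point of $(\xi'_n-\xi_n)/n$ on $D$ is nonpositive. If both sandpiles are recurrent, then $(\xi_n'-\xi_n)/n\to0$.
\end{corollary}

\begin{proof}
Take $W$ and $g$ from Lemma~\ref{lem:limit}. Suppose that $g>0$ on a set of positive $\mu$-measure. By Proposition~\ref{prop:wells}(b), some point $z$ has a neighborhood $B$, relatively compact in $D$, on whose boundary $W>W(z)$. For large $n$, the function $w_n$ is then smaller at a vertex near $z$ than at every outside neighbor of $B$. This contradicts Lemma~\ref{lem:min}. For the last claim, apply the first to $-w_n$ as well.
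\end{proof}

\section{Forests, unicycles, and the Mullin bijection}\label{sec:forests}

This section concerns only $M_n$. Give it a uniform spanning tree $T$, conditionally independent of everything else given the rooted map. The tour around $T$ from the root visits the corners in an order $1,\dots,2n$. Let $x(i)$ be the vertex of corner $i$, and call the half-edge following that corner \textit{step\/} $i$.

A step changes a coordinate $L$ if its edge is in $T$, and a coordinate $R$ otherwise. The change is $+1$ at the first step of an edge and $-1$ at the second. By Mullin's bijection \cite{Mullin,Sheffield}, $(L,R)$ is a uniform excursion of length $2n$ in the quadrant. (This is the hamburger-cheeseburger bijection used in \cite{SW}, with no fresh orders.) We need the following properties.
\begin{enumerate}
\item The steps $i<j$ of an edge $e$ are matching up and down steps. Put $J_e=\{i+1,\dots,j\}$.

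If $e\in T$, then $J_e$ is the set of corners of the subtree $S_e$ that $e$ separates from the root. The number $b_e$ of edges leaving $S_e$ is one more than the number of $R$-steps in $J_e$ that have no match in $J_e$.

If $e\notin T$, then $J_e$ is the set of corners inside the cycle of the unicycle $T\cup\{e\}$, where the inside is the side away from the root corner.
\item Moving the root a fixed number of steps along the tour preserves the law of the rooted pair $(M_n,T)$.
\item For $\eps>0$, the steps in $[\eps n,(2-\eps)n]$ have density at most $C(\eps)$ with respect to i.i.d.\ uniform steps.
\end{enumerate}
To see property 3, let $p_m(z)$ be the probability that simple random walk from the origin stays in the quadrant for $m$ steps and ends at $z$. Then $\sum_zp_m(z)\le C/m$ (see \cite[Section 1.3]{SW}). Splitting the walk in half gives $\max_zp_m(z)\le C/m^2$. Also $p_{2n}(0)=16^{-n}\mathrm{Cat}_n\mathrm{Cat}_{n+1}\ge cn^{-3}$. A middle word with displacement $d$ has density at most $\sum_zp_m(z)p_{m'}(z+d)/p_{2n}(0)$, where $m$ and $m'$ are the lengths of the two end pieces. This is bounded.

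For an interval $I$ of steps, let $V(I)$ be the set of non-root vertices whose parent edge has both of its steps in $I$. Every half-edge at such a vertex is a step of $I$.

For a uniform spanning tree of any finite connected graph with a sink, the Green's function is
\begin{equation}\label{eq:forest}
G(x,y)=\E\sum_{e\in T}\frac{\1\{x,y\in S_e\}}{b_e}.
\end{equation}
Indeed, by the matrix-tree theorem, $G(x,y)$ times the number of trees counts the two-component forests in which $x$ and $y$ lie in the component without the sink. Each such forest equals $T\setminus\{e\}$ for exactly $b_e$ pairs $(T,e)$. See \cite{KKW} for related uses of this identity.

\begin{proposition}\label{prop:exit}
There are random variables $\Theta_n$ with bounded means such that every vertex set $B$ of $M_n$ with $\mu_n(B)<1$ satisfies
\[
\max_x\EE_x\tau_B\le\Theta_n\,n\,\frac{\mu_n(B)^{1/4}}{1-\mu_n(B)} .
\]
\end{proposition}

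\begin{proof}
Put $\beta=\mu_n(B)$ and $\nu=(\1_B-\beta)\deg$, so that $\nu$ has total mass zero. The function $\psi=\sum_yG(\cdot,y)\nu(y)$ satisfies $\Delta\psi=-\nu$ at every vertex. Optional stopping gives $(1-\beta)\EE_x\tau_B\le2\max|\psi|$.

Let $k_e$ be the number of corners on the smaller side of the tree edge $e$. Then $|\nu(S_e)|\le\min(k_e,2n\beta)\le(2n\beta)^{1/4}k_e^{3/4}$. For a corner $c$ and a power of two $k\le n$, let $Y_k(c)$ be the sum of $1/b_e$ over the tree edges with $k\le k_e<2k$ whose smaller side contains $c$. If $x\in S_e$, then the smaller side of $e$ contains either $x$ or the root. So \eqref{eq:forest} gives
\[
\max|\psi|\le C(n\beta)^{1/4}\sum_kk^{3/4}\,\E\big[\max_cY_k(c)\,\big|\,M_n\big].
\]
It therefore suffices to prove that
\begin{equation}\label{eq:Ymax}
\E\max_cY_k(c)\le C\sqrt{n/k}.
\end{equation}

Each side of a tree edge is a cyclic interval of the tour. Let $Y_k'(c)$ be defined like $Y_k(c)$, but using only the sides that lie within distance $3n/4$ of $c$. Choose a net of $O(n/k)$ corners with gaps at most $\lceil k/4\rceil$. A side counted by $Y_k(c)$ is counted by $Y_k'(c')$, where $c'$ is a net corner nearest to its midpoint, and $c'$ is within distance $2k$ of $c$. Hence $\max_cY_k(c)\le C\max_{c'}Y'_k(c')$.

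Bounding the square of this maximum by the sum of the squares, and using properties 2 and 3, we reduce \eqref{eq:Ymax} to the bound $\E Y_k'(n)^2\le C$ for i.i.d.\ steps.

Condition on the positions and signs of the $L$-steps. This determines the intervals $J_e\ni n$ that are counted by $Y'_k(n)$. Their number $\mathcal N$ is at most one plus the range of $L$ over the $2k$ steps before $n$, so $\E\mathcal N^4\le Ck^2$.

Suppose that $J_e$ contains $r$ of the $R$-steps. Then $b_e-1$ has the law of $2\max_{i\le r}\Sigma_i-\Sigma_r$, for a simple random walk $\Sigma$ on $\Z$. By the reflection principle this equals $j\ge0$ with probability
\[
(j+1)\big(\P[\Sigma_r=j]-\P[\Sigma_r=j+2]\big)=\frac{2(j+1)^2}{r+j+2}\,\P[\Sigma_r=j].
\]
So $b_e^{-2}$ has conditional mean at most $2/(r+2)$.

Each $J_e$ contains the $\lfloor(k-1)/2\rfloor$ steps on one side of $n$. Hence $r\ge r_*$, where $r_*$ is the smaller of two binomial variables and $\E(r_*+2)^{-2}\le C/k^2$. Two applications of the Cauchy--Schwarz inequality give
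\[
\E Y_k'(n)^2\le\E\Big[\mathcal N\sum_eb_e^{-2}\Big]\le2\,\E\frac{\mathcal N^2}{r_*+2}\le C.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:good}
\textup{Call a subsequence \textit{good\/} if it is admissible and, in the case of $M_n$, has $\Theta_n$ bounded. For $M_n$, boundedness of $\Theta_n$ implies (A3). In either model, suppose that almost surely $Z_n\to0$ along every good subsequence. Then $Z_n\to0$ in probability. To see this, suppose that $\P[|Z_n|>\eps]>\eps$ infinitely often. For mated-CRT maps, pass to an almost surely admissible subsequence of these $n$. For $M_n$, choose $C$ with $\P[\Theta_n>C]<\eps/2$ for all $n$. By Fatou's lemma, with positive probability there is then a good subsequence on which $|Z_n|>\eps$.}
\end{remark}

We next show that closeness in the tour and closeness in space are the same for typical corners. Distances in the following lemma are spherical.

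\begin{lemma}\label{lem:local}
Let $c$ be a uniformly random corner, and let $\eps>0$.
\begin{enumerate}
\item[\textup{(a)}] For each $\delta>0$ there is $s>0$ such that, for large $n$, with probability at least $1-\eps$, all vertices within distance $s$ of $x(c)$ belong to $V([c-\delta n,c+\delta n])$.
\item[\textup{(b)}] There is $\delta'>0$ such that, for large $n$ and each $|j|\le\delta'n$, with probability at least $1-\eps$, the vertices $x(c)$ and $x(c+j)$ are within distance $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $\delta$ to be small. The intervals $J_e\ni c$ with $e\notin T$ are nested. Choose $e$ so that $J_e$ is the largest of them with $|J_e|\le\delta n$, and let $O$ be the set of vertices strictly inside its cycle. Then $O\subset V(J_e)$, $\mu_n(O)\le\delta/2$, and the complement of $O$ is connected.

Changing the tree edges incident to $O$ affects neither this cycle nor the larger ones. So, given the map, $c$, $e$, and the other tree edges, these edges form a uniform spanning tree of $O$ with its complement wired. Write $\mathcal F$ for this conditioning. By \eqref{eq:forest},
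\begin{equation}\label{eq:inside}
\EE_{x(c)}\tau_O=\E[\Xi\mid\mathcal F],\qquad\Xi=\sum_{f\in T:\ c\in J_f\subset J_e}\frac{|J_f|}{b_f}.
\end{equation}

Given $\delta$, there is $\kappa>0$ such that the following holds, for large $n$, with probability at least $1-3\delta$:
\begin{quote}
$(*)$ The edge $e$ exists, and at least $\kappa\sqrt n$ tree edges $f$ satisfy
\[
[c-\kappa n,c+\kappa n]\subset J_f\subset J_e\qquad\text{and}\qquad b_f\le\sqrt n/\kappa .
\]
\end{quote}
Indeed, $c$ is within $2\delta n$ of an end of the tour with probability about $2\delta$. Otherwise, by property 3, it suffices to check that $(*)$ has probability close to $1$ for i.i.d.\ steps, and this follows from Donsker's theorem in three steps.

First, for small $a$, the excursion of $R$ above level $R_c-\lfloor a\sqrt n\rfloor$ that straddles $c$ has length at most $\delta n$ and extends a macroscopic distance on both sides of $c$. It is contained in $J_e$. Second, for $a'\ll a$, the excursions of $L$ that straddle $c$ at depths between $a'\sqrt n$ and $2a'\sqrt n$ lie inside this excursion, and they also extend a macroscopic distance on both sides. Third, $b_f$ is at most one plus twice the range of $R$ on $J_e$.

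On $(*)$ we have $\Xi\ge\kappa^3n$. By \eqref{eq:inside} and Markov's inequality, $\EE_{x(c)}\tau_O\ge\kappa^3n/2$ with probability at least $1-6\delta$.

On the other hand, suppose that $O^c$ comes within distance $s$ of $x(c)$. Since $O^c$ is connected and carries most of the mass, it contains a path from there out of $B_r(x(c))$, for a small fixed $r$. With high probability $x(c)$ lies in a fixed compact subset of $\C$, on which Lemma~\ref{lem:hit} holds uniformly by compactness. So for any $\eps'>0$ and small enough $s$,
\[
\EE_{x(c)}\tau_O\le\EE_{x(c)}\tau_{B_r(x(c))}+\eps'\max_y\EE_y\tau_O .
\]
By Proposition~\ref{prop:exit}, the right side is less than $\kappa^3n/2$ with high probability when $r$ and $\eps'$ are small. This proves (a).

For (b), apply Wilson's algorithm given $\mathcal F$. The branch of $T$ from $x(c)$ to $O^c$ is the loop erasure of a walk stopped at $\tau_O$. This walk has expected duration at most $2\Theta_nn\delta^{1/4}$, and its starting point has law $\mu_n$. By Theorem~\ref{thm:A}, if $\delta$ is small then the branch has diameter at most $\eps/2$ with probability at least $1-\eps/4$.

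The same is true for the corner $c+j$, which is also uniform and independent of $T$. On $(*)$, if $|j|\le\kappa n$, the two corners select the same cycle and their branches meet. So we may take $\delta<\eps/6$ and $\delta'=\kappa$.
\end{proof}

\section{Density of the identity sandpile}\label{sec:identity}

We treat $M_n$ first. The graph formed by $V(I)$, with all other vertices merged into a sink, is determined by the steps in $I$. So is the total number of grains $Z(I)$ in $\iota_{V(I)}$, and $0\le Z(I)\le|I|$. We define
\[
\rho_\ell=\frac2\ell\,\E Z([1,\ell]),
\]
where the expectation is for i.i.d.\ steps. We have $\iota\le\deg-1$, and $V([1,\ell])$ has $\ell/4-O(\sqrt\ell)$ vertices on average. Hence $\limsup\rho_\ell\le3/2$.

\begin{proof}[Proof of Theorem~\ref{thm:identity} (tree-weighted maps)]
Fix $\psi\in C_c(D)$ and $\eps>0$. We will show that if $\ell/n\to\lambda$, with $\lambda>0$ small enough, then
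\begin{equation}\label{eq:lln}
\limsup_n\ \P\Big[\Big|\frac1n\sum_x\psi(x)\iota_D(x)-\rho_\ell\int\psi\,d\mu_n\Big|>\eps\Big]\le\eps .
\end{equation}
Cut the tour into blocks $I_j$ of $\ell$ steps, and let $\iota^*=\sum_j\iota_{V(I_j)}$. We first replace $\iota_D$ by $\iota^*$, and then apply the law of large numbers.

Cover the support of $\psi$ by finitely many disks of small radius $s$ inside $D$, and take a partition of unity $(\theta_i)$ subordinate to them. Call one of these disks \textit{interior\/} if all its vertices lie in a single $V(I_j)$.

On an interior disk, $\iota_D$ and $\iota^*$ are both recurrent, and they differ by the Laplacian of $v_D-v_{V(I_j)}$. Along good subsequences this integer function is $O(m_n)$, by \eqref{eq:vB} and Proposition~\ref{prop:exit}. By Corollary~\ref{cor:rigid} and Remark~\ref{rem:good}, the interior disks contribute $o(1)$ in probability to
\[
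\frac1n\sum_i\sum_x\theta_i(x)\psi(x)\big(\iota_D(x)-\iota^*(x)\big).
\]
The other disks contribute at most $2\|\psi\|_\infty$ times the $\mu_n$-measure of their union. Apply Lemma~\ref{lem:local}(a) with $\delta\ll\lambda$. It shows that this measure tends to $0$ in probability as $n\to\infty$ and then $s\to0$. Thus, for each fixed $\lambda$,
\begin{equation}\label{eq:patch}
\frac1n\sum_x\psi(x)\big(\iota_D(x)-\iota^*(x)\big)\to0\qquad\text{in probability}.
\end{equation}

Now fix a small $\delta$, take $\lambda\ll\delta$, and collect the blocks into groups of $k=\lfloor\delta/\lambda\rfloor$. Discard the first group, the last full group, and any remainder. This affects our sums by $O(\delta)$.

Let $\psi_K$ be the average of $\psi(x(i))$ over the corners $i$ of a group $K$. By Lemma~\ref{lem:local}(b), the expectation of $n^{-1}\sum_K\sum_{i\in K}|\psi(x(i))-\psi_K|$ is small when $\delta$ is small, uniformly in $\lambda$. Since $\iota^*\le\deg$, up to a small error we have
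\[
\frac1n\sum_x\psi(x)\iota^*(x)\approx\frac1n\sum_K\psi_K\sum_{I_j\subset K}Z(I_j).
\]
For i.i.d.\ steps, the inner sum has mean $k\ell\rho_\ell/2$ and variance at most $k\ell^2$. By property 3, replacing each inner sum by $k\ell\rho_\ell/2$ changes the right side by at most $C(\delta)\|\psi\|_\infty/\sqrt k$ in $L^1$. This error is small when $\lambda$ is small. What remains is $\rho_\ell\int\psi\,d\mu_n+O(\delta)$. Together with \eqref{eq:patch}, this proves \eqref{eq:lln}.

Suppose next that $\ell,\ell'\to\infty$ and that $\ell'/\ell$ converges in $(0,\infty)$. Choose $D$ and $\psi$ so that $\int\psi\,d\mu>1/2$ with probability at least $3/4$. Take $n=\lfloor\ell/\lambda\rfloor$ with $\lambda$ small, and apply \eqref{eq:lln} to both $\ell$ and $\ell'$. For $\eps<1/4$ this gives $\limsup|\rho_\ell-\rho_{\ell'}|\le4\eps$. Hence $\rho_\ell-\rho_{\ell'}\to0$. We may therefore replace $\rho_\ell$ by $\rho_n$ in \eqref{eq:lln}, which completes the proof.
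\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:identity} (mated-CRT maps)]
For an interval $I\subset\Z$, let $V(I)$ consist of the vertices of $I$ all of whose neighbors are in $I$. Then $Z(I)$ is determined by the increments of $(L,R)$ over the cells of $I$. Planarity gives $Z(I)\le6|I|$. Put $\rho_\ell=\E Z([1,\ell])/(3\ell)$, which is at most $2$ and, by Brownian scaling, does not depend on $n$.

The preceding proof now applies, with the following inputs. Disjoint blocks are exactly independent. Only a tight number of blocks meet the support of $\psi$, and they lie in a bounded disk, so (A3) bounds $v_{V(I_j)}$. The uniform continuity of $\eta$ replaces Lemma~\ref{lem:local}(b).

Finally, $\mu$-almost every point is visited only once by $\eta$ \cite{DMS}, and $\eta(s)\to\infty$ as $|s|\to\infty$. Such a point has a neighborhood that is visited only at nearby times. This replaces Lemma~\ref{lem:local}(a).
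\end{proof}

In both models, Lemma~\ref{lem:recurrent} shows that $\iota_D$ has at least $(1+o(1))\,n\mu(B)$ grains in each smaller disk $B$ with $\mu(\partial B)=0$. So Theorem~\ref{thm:identity} implies that $\liminf\rho_n\ge1$.

\section{Sandpile shape}\label{sec:shape}

\begin{lemma}\label{lem:unique}
For $0<t<\mu(\C)$, problem \eqref{eq:obstacle} has at most one solution that is bounded near $\infty$. Any such solution satisfies $\mu(\Lambda_t)=t$.
\end{lemma}

\begin{proof}
The average of a solution over $\partial B_r(0)$ has derivative $(\mu(\Lambda_t\cap B_r(0))-t)/2\pi$ with respect to $\log r$. Boundedness therefore forces $\mu(\Lambda_t)=t$.

If $U$ and $U'$ are solutions, then $U-U'$ extends continuously to $0$ and is subharmonic on $\{U>U'\}$. So $(U-U')^+$ is a bounded subharmonic function on $\C$, and hence constant. A positive constant would give $U>0$ everywhere, and so $\mu(\C)=t$. Thus $U\le U'$, and by symmetry $U=U'$.
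\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:tree} and~\ref{thm:crt} (odometer)]
It is enough to prove convergence along a further subsequence of any given subsequence. So we may assume that $\rho_n\to\rho\geq 1$, and that almost surely $\iota_D/n\to\rho\mu$ on each disk $D=B_R(0)$ with $R\ge2$ an integer. By Remark~\ref{rem:good}, we may fix a realization and work along a good subsequence. We pass to further subsequences freely. In particular, $\sigma_n/n\to f\mu$ vaguely on $\C$, with $f$ bounded and nonnegative.

Let $b_n$ be the maximum of $u_n$ over the vertices outside $B_1(0)$ and their neighbors. The function $u_n$ has finite support and is subharmonic except at $o$. So this maximum is attained at a vertex $x_n$ with $|x_n|\to1$. In $D=B_R(0)$ we have
\[
u_n=N_nG_n^D(\cdot,o)-\sum_yG_n^D(\cdot,y)\sigma_n(y)+H_n,
\]
where $H_n$ is harmonic and $H_n\le b_n$.

The second term is $O(m_n)$ by (A3). The first term, divided by $m_n$, converges to $\rho t\,G_D(\cdot,0)$ away from $0$ by Lemma~\ref{lem:limit}. Hence $b_n-H_n(x_n)=O(m_n)$. By the Harnack inequality, $b_n-H_n=O(m_n)$ locally uniformly in $D$.

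Apply Lemma~\ref{lem:limit} to $u_n-b_n-N_nG_n^D(\cdot,o)$, for each $R$. We obtain
\[
\frac{u_n-b_n}{m_n}\to W\text{ locally uniformly in }\C\setminus\{0\},\qquad\Delta W=f\mu-\rho t\,\delta_0,
\]
with $W\le0$ outside $B_1(0)$.

We now compare the pile with the identity. In $D\setminus\{0\}$,
\[
\Delta(u_n-b_n-v_D)=\sigma_n-\iota_D,
\]
and the integer function on the left is locally $O(m_n)$. By Lemma~\ref{lem:recurrent} and Corollary~\ref{cor:rigid}, $f=\rho$ holds $\mu$-almost everywhere on any open subset of $\C\setminus\{0\}$ whose compact subsets eventually lie in $A_n$.

If $b_n/m_n\to\infty$, this applies to all of $\C\setminus\{0\}$. Then $\rho\mu(\C)\le\lim N_n/n=\rho t$, which is false. So we may assume that $b_n/m_n$ converges. Then $u_n/(\rho m_n)$ converges locally uniformly in $\C\setminus\{0\}$ to a function $U\ge0$. This function is bounded near $\infty$ and satisfies $\Delta U=(f/\rho)\mu-t\delta_0$.

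On $\{U>0\}$ we have $f=\rho$ almost everywhere, by the comparison above. Every point of $\{U=0\}$ is a local minimum of $U$, so $f=0$ almost everywhere there, by Proposition~\ref{prop:wells}(a). Thus $U$ solves \eqref{eq:obstacle}. This proves that $U_t$ exists, and Lemma~\ref{lem:unique} gives \eqref{eq:odometer}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:tree} and~\ref{thm:crt} (sand and toppled set)]
We have shown that $\sigma_n/n\to\rho\mu|_{\Lambda_t}$ vaguely on $\C$. The limit has mass $\rho t=\lim N_n/n$, so no mass escapes to $\infty$ or into the sink. This gives the second limit in \eqref{eq:shape}.

For the first limit, fix $\eps>0$. Choose compact sets $K',K\subset\Lambda_t\setminus\{0\}$, with $K'$ in the interior of $K$, such that $\mu(\Lambda_t\setminus K')<\eps$. For large $n$, all vertices of $K$ lie in $A_n$ by \eqref{eq:odometer}, and at most $3\eps n$ grains lie outside $K$.

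The edges incident to $F=A_n\setminus K$ are of three kinds.
\begin{enumerate}
\item Those with both ends in $F$ number at most $\sigma_n(F)$, by Lemma~\ref{lem:recurrent}.
\item Those leading out of $A_n$ number at most $\sigma_n(A_n^c)$, since each has delivered a grain to a vertex that never topples.
\item Those leading into $K$ number at most $3\eps n$ for large $n$, since they end near $\partial K$, where $\mu$ has mass less than $\eps$.
\end{enumerate}
The first two kinds together number at most $3\eps n$, because $F$ and $A_n^c$ are disjoint and lie outside $K$. Hence $\mu_n(F)\le6\eps$ for large $n$. Letting $\eps\to0$ gives $\mu_n|_{A_n}\to\mu|_{\Lambda_t}$.
\end{proof}

\end{document}
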